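\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\V}{\mathbb{V}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hr}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\eps}{\varepsilon}
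\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\curl}{curl}

\title{Existence of weak solutions to quasilinear wave and Maxwell equations for all finite-energy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the quasilinear wave equation $\partial_t^2y=\di DW(\nabla y)$ has a global weak solution for all initial data of finite energy, in every space dimension. Here $W$ is any convex $C^1$ function with $p$-growth, $p\neq2$. The same holds for the three-dimensional Maxwell equations in a Kerr medium. The solutions satisfy a time-integrated energy inequality, which implies the weak-strong uniqueness principle. In the standard settings they can be chosen to conserve energy outside one arbitrarily short time interval. The proof rests on an explicit formula for the relaxed energy. This energy is not convex, but it becomes convex after two integrations in time. We also determine the weak closure of the solution set and show that it is convex.
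\end{abstract}

\tableofcontents

\section{Introduction}

A basic open question on hyperbolic conservation laws in several space dimensions is whether weak solutions exist for large data and for all times. Smooth solutions break down, and approximate solutions are usually bounded only in the energy norm, which does not allow a passage to the limit in the flux. The usual response is to enlarge the notion of solution. Examples are measure-valued solutions \cite{DiPerna85,FKMT} and the energy-variational solutions of Eiter and Lasarzik \cite{EL}. The latter exist for a large class of systems, form a convex and weakly$^*$ closed set, and obey the weak-strong uniqueness principle. Such concepts leave open whether the equations themselves can be solved. In this article we show that they can, for a class of systems that contains two classical models.

We consider conservation laws of the form
\begin{subequations}\label{eq}
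\begin{alignat}{2}
\partial_t v+\A^*DW(\xi)=0,\qquad \partial_t\xi-\A v&=0 &&\quad\text{in }\Omega\times(0,\infty),\\
(v,\xi)(\cdot,0)&=(v_0,\xi_0) &&\quad\text{in }\Omega .
\end{alignat}
\end{subequations}
Here $\Omega$ is the torus $\T$ or a bounded open subset of $\R^d$, the function $W$ is convex, and $\A$ is the gradient, the curl or the divergence, with formal adjoint $\A^*$. The role of the entropy is played by the energy
\[
\E(v,\xi)=\int_\Omega\tfrac12|v|^2+W(\xi)\de x .
\]
For $\A=\nabla$ and $(v,\xi)=(\partial_ty,\nabla y)$ we obtain the quasilinear wave equation
\begin{equation}\label{wave}
\partial_t^2y-\di DW(\nabla y)=0 ,
\end{equation}
with $\partial_t^2y=\di(|\nabla y|^{p-2}\nabla y)$ as the model case. For $\A=\curl$ we obtain Maxwell's equations in a nonlinear dielectric, and for $\A=\di$ the equation $\partial_t^2\xi=\Delta W'(\xi)$.

The existence of global weak solutions to \eqref{wave} is an old problem, usually attributed to J.-L.~Lions \cite{Lions}. For $d=1$ it was solved by compensated compactness under conditions on the nonlinearity \cite{DiPerna83,Shearer}; see \cite{Bressan,Dafermos} for the one-dimensional theory in general. For $d\geq2$ and large data, weak solutions are known after a damping term has been added, see for example \cite{Biazutti}. Without damping one has measure-valued solutions \cite{MNRR,Demoulini,Rieger}. For the Kerr model the Riemann problem is understood \cite{Aregba}. To our knowledge, global weak solutions for general data were not known for either model in more than one dimension, with or without an energy inequality.

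The situation is better for the incompressible Euler equations. The convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS09,DLS10} gives weak solutions for all data \cite{Wiedemann}, and weak solutions with energy inequality for a dense set of data \cite{SW}. Very recently, Demmel and Wiedemann \cite{DW} obtained the energy inequality for all data. They restart a subsolution at a time when it has lost energy, form a convex combination with the original one, and mollify at a time-dependent scale. We use all three of these ideas. Their argument relies on the fact that the energy of an Euler subsolution behaves convexly under averaging. For \eqref{eq} this fails, because the div-curl lemma \cite{Tartar} forces every oscillation of $\xi$ to be accompanied by an oscillation of $v$.

We show that \eqref{eq} has a global weak solution for all data of finite energy, and that this solution satisfies
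\begin{equation}\label{adm}
\int_0^T(T-t)\,\E(v(t),\xi(t))\de t\leq\frac{T^2}{2}\,\E(v_0,\xi_0)\qquad\text{for all }T>0 .
\end{equation}
This is the usual energy inequality integrated twice in time, and it is strong enough for weak-strong uniqueness. For the periodic problem, and for the Dirichlet problem for \eqref{wave}, we can prove more if $p>2d/(d+2)$. The energy then equals its initial value at almost all times outside an interval of length $\eps$, and it never exceeds this value by more than $\eps$. We do not know whether the exceptional interval can be removed, and we make no claim about the local entropy inequality.

To explain the main idea, we treat the stress $\sigma$ as an independent unknown and ask how much energy is needed to produce a state $(v,\xi,\sigma)$ as the mean of oscillating states with $\sigma=DW(\xi)$. Suppose that $\xi$ oscillates between values $\xi_i$ with weights $\lambda_i$. By the div-curl lemma, the variance of $v$ must equal the covariance of $\xi$ and $DW(\xi)$. The energy density is therefore at least
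\begin{equation}\label{h.intro}
h(v,\xi,\sigma)=\tfrac12|v|^2+g(\xi,\sigma)-\tfrac12\,\xi\cdot\sigma ,
\end{equation}
where $g$ is the convex envelope of $W(\xi)+\frac12\xi\cdot DW(\xi)$ on the graph of $DW$. Our first observation is that this bound is sharp. Since $DW$ is monotone, any two points of its graph differ by the amplitude of a plane wave, and $h$ is affine along the waves that matter. Our second observation is that, although $h$ is not convex, the non-convex part is a second time derivative:
\[
\int_\Omega h\de x=\text{convex functional}+\frac14\frac{\mathrm d^2}{\mathrm dt^2}\Big\|\int_0^tv\de s\Big\|_{L^2}^2 .
\]
After two integrations in time the last term is convex as well. This is why \eqref{adm} is the natural admissibility condition here, and it restores the convexity needed for the restart argument.

The article is organized as follows. In Section~\ref{sec:pre} we state the main results and study the function $h$. Section~\ref{sec:relaxed} treats the relaxed problem and the weak-strong uniqueness principle. In Section~\ref{sec:weak} we pass from relaxed solutions to weak solutions and prove the main results. Section~\ref{sec:models} contains the applications to the wave equation and to Maxwell's equations.

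\section{Preliminaries and main result}\label{sec:pre}

\subsection{Notation}

Let $d\geq1$ and $A_1,\dots,A_d\in\R^{l\times k}$. We set $\A=\sum_jA_j\partial_j$, $\A^*=-\sum_jA_j^T\partial_j$ and $A(n)=\sum_jn_jA_j$ for $n\in\R^d$. We write $\langle f,f'\rangle=\int_\Omega f\cdot f'\de x$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. For $p\in(1,\infty)$ and $q=p/(p-1)$ let
\[
\X=L^2(\Omega;\R^k)\times L^p(\Omega;\R^l)\times L^q(\Omega;\R^l).
\]
Elements of $\X$, and points of $Z=\R^k\times\R^l\times\R^l$, are written as $z=(v,\xi,\sigma)$. We also write $\E(z)$ for $\E(v,\xi)$. The constitutive set is
\[
K=\{(v,\xi,\sigma)\in Z\mid\sigma=DW(\xi)\}.
\]
By $L^\infty_{\rm loc}(\X)$ we denote the space of functions on $[0,\infty)$ that belong to $L^\infty(0,T;\X)$ for every $T$. Weak$^*$ convergence refers to all of these spaces.

Boundary conditions are encoded in a closed subspace $\V$ of the graph space
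\[
\{\varphi\in L^2(\Omega;\R^k)\mid\A\varphi\in L^p(\Omega;\R^l)\}.
\]
We only require that $\V$ contains $C_c^\infty(\Omega;\R^k)$. Then $\V$ is separable, reflexive and dense in $L^2$.

\subsection{Main result}

The following assumptions are made throughout.

\begin{hypothesis}\label{hypo}
\begin{enumerate}[label=(\alph*)]
\item The function $W\in C^1(\R^l)$ is convex with $W\geq W(0)=0$. There are $p\in(1,\infty)\setminus\{2\}$ and $C>0$ such that
\[
C^{-1}|\xi|^p-C\leq W(\xi)\leq C(1+|\xi|^p).
\]
\item For every unit vector $n$, the matrix $P(n)=A(n)A(n)^T$ is an orthogonal projection. If $a,b\in\R^l$ satisfy $a\neq0$ and $a\cdot b=0$, then there is a unit vector $n$ with $P(n)a=a$ and $P(n)b=0$.
\end{enumerate}
\end{hypothesis}

Part (b) holds for the gradient of a scalar, where $P(n)=n\otimes n$ and $n=a/|a|$. It holds for the curl in $\R^3$, where $P(n)=I-n\otimes n$ and $n=b/|b|$, or any $n\perp a$ if $b=0$. It holds for the divergence, where $l=1$ and $P(n)=1$. Part (a) implies
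\begin{equation}\label{DW}
DW(0)=0,\qquad |DW(\xi)|\leq C(1+|\xi|^{p-1}),\qquad \xi\cdot DW(\xi)\geq W(\xi).
\end{equation}

We fix initial data $(v_0,\xi_0)\in L^2(\Omega;\R^k)\times L^p(\Omega;\R^l)$ and set $E_0=\E(v_0,\xi_0)$.

\begin{definition}[Subsolutions and weak solutions]\label{def:sub}
We call $z=(v,\xi,\sigma)\in L^\infty_{\rm loc}(\X)$ a \emph{subsolution} if, for a.a.\ $t>0$, the function $u(t)=\int_0^tv\de s$ belongs to $\V$ and
\begin{equation}\label{lin}
\xi(t)=\xi_0+\A u(t),\qquad
\langle v(t),\varphi\rangle=\langle v_0,\varphi\rangle-\int_0^t\langle\sigma,\A\varphi\rangle\de s\quad\text{for all }\varphi\in\V .
\end{equation}
A subsolution with $\sigma=DW(\xi)$ a.e.\ is a \emph{weak solution} to \eqref{eq}. A weak solution is \emph{admissible} if it satisfies \eqref{adm}.
\end{definition}

We always choose the representative for which $(v,\xi)$ is weakly continuous in time. Then \eqref{lin} holds for every $t\geq0$. The set of subsolutions is convex and sequentially weakly$^*$ closed. For one refinement we use the condition
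\begin{equation}\label{C}
p>\frac{2d}{d+2},\quad\text{and either }\Omega=\T\text{, or }\A=\nabla\text{ and }\V=W_0^{1,p}(\Omega).
\end{equation}

\begin{theorem}[Existence of weak solutions]\label{thm:main}
For all initial data $(v_0,\xi_0)\in L^2\times L^p$ there exists an admissible weak solution $z\in L^\infty(0,\infty;\X)$ to \eqref{eq}. If \eqref{C} holds and $\eps>0$, it can be chosen such that $\E(z(t))\leq E_0+\eps$ for all $t$, and $\E(z(t))=E_0$ for a.a.\ $t$ outside an interval of length $\eps$.
\end{theorem}

To describe the set of all admissible weak solutions, let $G(\xi)=W(\xi)+\frac12\xi\cdot DW(\xi)$ and
\begin{equation}\label{g}
g(\xi,\sigma)=\inf\Big\{\sum_i\lambda_iG(\xi_i)\Bigm|\lambda_i\geq0,\ \sum_i\lambda_i=1,\ \sum_i\lambda_i\big(\xi_i,DW(\xi_i)\big)=(\xi,\sigma)\Big\},
\end{equation}
where the sums are finite. We define $h$ by \eqref{h.intro} and call $\Hr(z)=\int_\Omega h(z)\de x$ the \emph{relaxed energy}.

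\begin{definition}[Relaxed solutions]\label{def:rel}
A subsolution $z$ is a \emph{relaxed solution} if
\[
S_z(T):=\int_0^T(T-t)\big(E_0-\Hr(z(t))\big)\de t\geq0\qquad\text{for all }T>0 .
\]
It is \emph{strict after} $\tau\geq0$ if in addition $\inf_{T\geq t}S_z(T)/T>0$ for every $t>\tau$.
\end{definition}

\begin{theorem}[Solution set]\label{thm:set}
The set of relaxed solutions is non-empty, convex and sequentially weakly$^*$ closed. A pair $(v,\xi)$ can be completed to a relaxed solution $(v,\xi,\sigma)$ if and only if it is the weak$^*$ limit of a sequence of admissible weak solutions with the same initial data. Moreover, there is $t_*\in[0,\infty]$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item On $[0,t_*)$ all relaxed solutions coincide with one weak solution, whose energy equals $E_0$ a.e.
\item For every $T>t_*$ there are infinitely many admissible weak solutions that are pairwise different on $[0,T]$.
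\end{enumerate}
\end{theorem}

Both theorems are proved in Subsection~\ref{subsec:proofs}.

\begin{remark}[Energy-variational solutions]
In the concept of \cite{EL}, the error in the flux is bounded by a multiple of the energy defect. Relaxed solutions are of the same type, but they charge the exact amount of energy $h-\frac12|v|^2-W(\xi)$ for the error $\sigma-DW(\xi)$. They retain convexity, closedness and weak-strong uniqueness, and by Theorem~\ref{thm:set} each of them is a limit of weak solutions.
\end{remark}

\begin{remark}[Scope]
The assumption $p\neq2$ is used only for the upper bound on $g$ in Lemma~\ref{lem:h}. All results hold for $p=2$ whenever this bound holds. Hypothesis~\ref{hypo}(b) fails for the gradient of a vector field in dimension $d\geq2$, so three-dimensional elasticity is not covered.
\end{remark}

\subsection{Auxiliary results}

We begin with the properties of the relaxed energy.

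\begin{lemma}\label{lem:h}
The function $g$ is convex and continuous, and the infimum in \eqref{g} is attained with $N=2l+2$ points. There is $C>0$ such that
\begin{equation}\label{growth}
0\leq g(\xi,\sigma)\leq C(1+|\xi|^p+|\sigma|^q),\qquad |v|^2+|\xi|^p+|\sigma|^q\leq C(1+h(z)).
\end{equation}
Moreover, $h(z)\geq\frac12|v|^2+W(\xi)$, with equality if and only if $z\in K$. The functional $\Hr$ is Lipschitz continuous on bounded subsets of $\X$.
\end{lemma}

\begin{proof}
\textit{Step 1: Upper bound.} By definition, $g$ is convex with values in $[0,\infty]$, and its conjugate is
\[
g^*(\alpha,\beta)=\sup_{\zeta\in\R^l}\big[\alpha\cdot\zeta+\beta\cdot DW(\zeta)-G(\zeta)\big]\geq0 .
\]
Let $R=\max\{|\alpha|^{1/(p-1)},|\beta|\}$. We claim that $\liminf_{R\to\infty}R^{-p}g^*(\alpha,\beta)>0$. Otherwise there is a sequence with $R\to\infty$ and $R^{-p}g^*\to0$ along which $R^{1-p}|\alpha|\to a$ and $R^{-1}|\beta|\to b$, where $\max\{a,b\}=1$. For fixed $r>0$ we choose $\zeta$ of length $rR$, first in the direction of $\alpha$ and then in the direction of $\beta$. By \eqref{DW} and the growth of $W$, we obtain in the limit
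\[
ra\leq Cr^{p-1}b+Cr^p,\qquad C^{-1}r^{p-1}b\leq ra+Cr^p .
\]
Now let $r\to0$. If $p>2$, the first inequality gives $a=0$, and then the second gives $b=0$. If $p<2$, the second gives $b=0$, and then the first gives $a=0$. This contradiction proves the claim.

Hence $g^*\geq c(|\alpha|^q+|\beta|^p)-C$ with $c>0$, so that $g^{**}\leq C(1+|\xi|^p+|\sigma|^q)$. In particular, the convex set $\{g<\infty\}$ is dense and thus equal to $\R^{2l}$. Therefore $g$ is continuous and $g=g^{**}$.

\textit{Step 2: Attainment.} By Carath\'eodory's theorem, $N$ points suffice in \eqref{g}. We have
\begin{equation}\label{super}
|\zeta|^p+|DW(\zeta)|^q\leq C(1+W(\zeta))\leq C(1+G(\zeta)).
\end{equation}
Consequently, along any sequence for which $\lambda_iG(\xi_i)$ is bounded,
\begin{equation}\label{noconc}
\lambda_i\to0\quad\text{implies}\quad\lambda_i\big(\xi_i,DW(\xi_i)\big)\to0 ,
\end{equation}
while $\xi_i$ is bounded if $\lambda_i$ stays away from zero. Passing to a subsequence of a minimizing sequence and discarding the points whose weights tend to zero, we obtain a minimizer.

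\textit{Step 3: Lower bounds.} For a minimizer we have
\[
h(z)=\tfrac12|v|^2+\sum_i\lambda_iW(\xi_i)+\tfrac14\sum_{i,j}\lambda_i\lambda_j(\xi_i-\xi_j)\cdot\big(DW(\xi_i)-DW(\xi_j)\big).
\]
The last sum is non-negative since $DW$ is monotone. Jensen's inequality and \eqref{super} now give the second estimate in \eqref{growth}, as well as $h(z)\geq\frac12|v|^2+W(\xi)$. In the case of equality, $W$ agrees with its tangent plane at $\xi$ in every point $\xi_i$ with $\lambda_i>0$. Then $DW(\xi_i)=DW(\xi)$ for these points, so $z\in K$. If $z\in K$, the choice of a single point in \eqref{g} gives equality.

Finally, $\int_\Omega g\de x$ is convex and bounded on bounded subsets of $\X$, hence Lipschitz continuous on such sets. The remaining terms of $\Hr$ are continuous quadratic forms.
\end{proof}

The next lemma shows that the graph of $g$ contains a segment through every point outside $K$. The choice of the segment follows \cite{DLS09}.

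\begin{lemma}\label{lem:segment}
For every compact set $M\subset Z\setminus K$ there is $\gamma>0$ with the following property. For each $(v,\xi,\sigma)\in M$ there are $\hat\xi,\hat\sigma\in\R^l$ with
\[
\hat\xi\cdot\hat\sigma\geq0,\qquad\gamma\leq|\hat\xi|\leq\gamma^{-1},\qquad|\hat\sigma|\leq\gamma^{-1},
\]
such that $s\mapsto g(\xi+s\hat\xi,\sigma+s\hat\sigma)$ is affine on $[-1,1]$.
\end{lemma}

\begin{proof}
Take a minimizer in \eqref{g} with $N$ points, where $\lambda_1$ is the largest weight. Choose $j$ such that $\lambda_j|\xi_j-\xi_1|$ is maximal, and set
\[
\hat\xi=\lambda_j(\xi_j-\xi_1),\qquad\hat\sigma=\lambda_j\big(DW(\xi_j)-DW(\xi_1)\big).
\]
Then $\hat\xi\cdot\hat\sigma\geq0$. The upper bounds follow from \eqref{super}, since $\lambda_iG(\xi_i)\leq\max_Mg$ and $\lambda_1\geq1/N$. Moving the weight $s\lambda_j$ from $\xi_1$ to $\xi_j$ is allowed for $|s|\leq1$, and it shows
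\[
g(\xi+s\hat\xi,\sigma+s\hat\sigma)\leq g(\xi,\sigma)+s\lambda_j\big(G(\xi_j)-G(\xi_1)\big).
\]
Since the left-hand side is convex in $s$ and equality holds at $s=0$, equality holds on $[-1,1]$.

Suppose that $\hat\xi\to0$ along a sequence in $M$. After passing to a subsequence, $\xi_1\to\bar\xi$, and for each $i$ either $\xi_i\to\bar\xi$ or $\lambda_i\to0$. By \eqref{noconc}, $(\xi,\sigma)\to(\bar\xi,DW(\bar\xi))$. This is impossible because $M$ is compact and disjoint from $K$.
\end{proof}

A \emph{perturbation on} $(a,b)\subset(0,\infty)$ is a triple $w=(\partial_t\phi,\A\phi,\varsigma)$, where $\phi$ and $\varsigma$ are smooth, have compact support in $\Omega\times(a,b)$, and satisfy $\partial_t^2\phi+\A^*\varsigma=0$. The sum of a subsolution and a perturbation is a subsolution, and $u$ is unchanged outside $(a,b)$.

\begin{lemma}[Plane waves]\label{lem:wave}
Let $\hat\xi\neq0$ and $\hat\xi\cdot\hat\sigma\geq0$. Then there are a unit vector $n$, a speed $c\geq0$ and $\hat v\in\R^k$ with $|\hat v|^2=\hat\xi\cdot\hat\sigma$ such that the following holds. If $Q\subset\Omega$ is an open cube and $\chi\in C_c^\infty(Q\times(a,b))$, then there are perturbations $w^\omega$, supported in the support of $\chi$, with
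\[
w^\omega=(\hat v,\hat\xi,\hat\sigma)\,\chi\cos\big(\omega(n\cdot x-ct)\big)+O(\omega^{-1})\qquad\text{uniformly as }\omega\to\infty .
\]
\end{lemma}

\begin{proof}
Let $c^2=\hat\xi\cdot\hat\sigma/|\hat\xi|^2$. We apply Hypothesis~\ref{hypo}(b) to the orthogonal vectors $\hat\xi$ and $\hat\sigma-c^2\hat\xi$ and find $n$ with $P(n)\hat\xi=\hat\xi$ and $P(n)\hat\sigma=c^2\hat\xi$. Set
\[
f=\omega^{-2}\chi\cos\big(\omega(n\cdot x-ct)\big),\qquad\phi=\A^*(f\hat\xi),\qquad\varsigma=-\partial_t^2f\,\hat\xi-(\Delta+\A\A^*)(f\hat\sigma).
\]
For every unit vector $n'$ we have $P(n')A(n')=A(n')$, which means that $\A^*(\Delta+\A\A^*)=0$. Hence $\partial_t^2\phi+\A^*\varsigma=0$. The leading amplitudes of $\partial_t\phi$, $\A\phi$ and $\varsigma$ are
\[
\hat v:=-cA(n)^T\hat\xi,\qquad P(n)\hat\xi=\hat\xi,\qquad c^2\hat\xi+\hat\sigma-P(n)\hat\sigma=\hat\sigma,
\]
respectively, and $|\hat v|^2=c^2\,\hat\xi\cdot P(n)\hat\xi=\hat\xi\cdot\hat\sigma$.
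\end{proof}

\section{Properties and existence of relaxed solutions}\label{sec:relaxed}

\subsection{General properties}

The hidden convexity of the relaxed problem comes from the virial identity. We use the convex functional
\[
\G(z)=\int_\Omega g(\xi,\sigma)-\tfrac12\,\xi_0\cdot\sigma\de x .
\]

\begin{proposition}\label{prop:virial}
Every subsolution satisfies
\begin{equation}\label{virial}
\Hr(z)=\G(z)+\frac14\frac{\mathrm d^2}{\mathrm dt^2}\|u\|^2\qquad\text{a.e.\ in }(0,\infty),
\end{equation}
and
\begin{equation}\label{S}
S_z(T)=\frac{T^2}{2}E_0-\int_0^T(T-t)\,\G(z(t))\de t-\frac14\|u(T)\|^2 .
\end{equation}
In particular, $z\mapsto S_z(T)$ is concave and sequentially weakly$^*$ upper semicontinuous on the set of subsolutions. The set of relaxed solutions is convex and sequentially weakly$^*$ closed.
\end{proposition}

\begin{proof}
For $s<t$ we use \eqref{lin} with $\varphi=u(s)$ and obtain
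\[
\langle u,v\rangle\Big|_s^t=\langle u(t)-u(s),v(t)\rangle-\int_s^t\langle\sigma(r),\A u(s)\rangle\de r .
\]
Thus $\langle u,v\rangle=\frac12\ddt\|u\|^2$ is locally Lipschitz continuous. Let $s$ be a Lebesgue point of $z$. We divide by $t-s$, let $t\searrow s$, and use the weak continuity of $v$. This gives
\[
\ddt\langle u,v\rangle=\|v\|^2-\langle\sigma,\xi-\xi_0\rangle ,
\]
which is \eqref{virial}. Since $u(0)=0$, two integrations yield \eqref{S}. The last two terms in \eqref{S} are concave and continuous in $z$, and the remaining assertions follow.
\end{proof}

By Lemma~\ref{lem:h}, the admissible weak solutions are exactly the relaxed solutions with values in $K$.

\subsection{Relative energy and weak-strong uniqueness}

The classical relative entropy argument \cite{Dafermos} needs no more than \eqref{adm}.

\begin{proposition}[Weak-strong uniqueness]\label{prop:ws}
Let $\bar z$ be a weak solution on $[0,T]$ with $\bar v\in C^1([0,T];L^2)\cap C([0,T];\V)$ and $\A\bar v\in L^\infty(\Omega\times(0,T))$. Assume that $\bar\xi$ takes values in a compact subset of an open set on which $W$ is of class $C^3$ and $D^2W$ is positive definite. Then every admissible weak solution $z$ with the same initial data coincides with $\bar z$ on $[0,T]$.
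\end{proposition}

\begin{proof}
We have $\partial_t\bar\sigma=D^2W(\bar\xi)\A\bar v$ and $\langle\bar\sigma,\A\varphi\rangle=-\langle\partial_t\bar v,\varphi\rangle$ for $\varphi\in\V$. In particular, $\E(\bar z)=E_0$. Taking difference quotients as in the previous proof, we find
\[
\ddt\big(\langle v,\bar v\rangle+\langle\xi,\bar\sigma\rangle\big)=\big\langle\A\bar v,\,D^2W(\bar\xi)\xi-DW(\xi)\big\rangle ,
\]
and the same identity holds with $\bar z$ in place of $z$. Let $W(\xi|\bar\xi)=W(\xi)-W(\bar\xi)-DW(\bar\xi)\cdot(\xi-\bar\xi)$. The relative energy $R=\int_\Omega\frac12|v-\bar v|^2+W(\xi|\bar\xi)\de x$ then satisfies
\[
R(t)=\E(z(t))-E_0+\int_0^t\big\langle\A\bar v,\,DW(\xi)-DW(\bar\xi)-D^2W(\bar\xi)(\xi-\bar\xi)\big\rangle\de s .
\]
The second factor is bounded pointwise by $CW(\xi|\bar\xi)$. This follows from Taylor's formula for $\xi$ near $\bar\xi$, and from convexity and the growth conditions otherwise. Hence $R(t)\leq\E(z(t))-E_0+C\int_0^tR\de s$. We integrate twice and use \eqref{adm}. The function $J(t)=\int_0^t(t-s)R(s)\de s\geq0$ then satisfies $J(t)\leq C\int_0^tJ\de s$. By Gronwall's lemma, $J=0$, so that $z=\bar z$.
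\end{proof}

By Theorem~\ref{thm:set}, the conclusion extends to relaxed solutions, and $t_*\geq T$.

\subsection{Existence of relaxed solutions}

\begin{proposition}\label{prop:galerkin}
There exists a relaxed solution whose norm in $L^\infty(0,\infty;\X)$ is bounded by a non-decreasing function of $E_0$. If \eqref{C} holds, it can be chosen such that $\Hr(z(t))\leq E_0$ for a.a.\ $t$.
\end{proposition}

\begin{proof}
\textit{Step 1: Galerkin approximation.} Let $\V_j\subset\V$ be increasing finite-dimensional subspaces with dense union. On the torus we take trigonometric polynomials of degree at most $j$. We look for $u_j(t)\in\V_j$ such that
\[
\langle\partial_t^2u_j,\varphi\rangle+\langle DW(\xi_0+\A u_j),\A\varphi\rangle=0\qquad\text{for all }\varphi\in\V_j ,
\]
where $u_j(0)=0$ and $\partial_tu_j(0)$ is the $L^2$ projection of $v_0$ onto $\V_j$. Set $v_j=\partial_tu_j$, $\xi_j=\xi_0+\A u_j$ and $\sigma_j=DW(\xi_j)$. Peano's theorem gives a local solution. Testing with $v_j$ shows that $\E(z_j)$ is constant and at most $E_0$. Hence the solution is global and $(z_j)$ is bounded in $L^\infty(0,\infty;\X)$. A subsequence converges weakly$^*$ to a subsolution $z$, and $u_j(t)\rightharpoonup u(t)$ in $L^2$ for every $t$.

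Since $z_j$ takes values in $K$, we have $\Hr(z_j)=\E(z_j)$. Testing with $u_j$ therefore gives
\begin{equation}\label{virialj}
\G(z_j)+\frac14\frac{\mathrm d^2}{\mathrm dt^2}\|u_j\|^2=\E(z_j)\leq E_0 .
\end{equation}
We integrate twice and use weak lower semicontinuity. By \eqref{S}, $S_z\geq0$.

\textit{Step 2: Pointwise bound.} Under \eqref{C}, $u_j(t)\to u(t)$ strongly in $L^2$. For $\V=W_0^{1,p}(\Omega)$ this is Rellich's theorem. On the torus let $\Pi=(-\Delta)^{-1}\A^*\A$, with $\Pi=0$ on constants. By Hypothesis~\ref{hypo}(b), $\Pi$ is an orthogonal projection in $L^2$ that preserves $\V_j$, and $\A(I-\Pi)=0$. The Galerkin equations give $(I-\Pi)u_j(t)=t(I-\Pi)v_j(0)$, which converges strongly. By the Calder\'on--Zygmund inequality, $\Pi u_j(t)$ is bounded in $W^{1,p}(\T)$, which embeds compactly into $L^2(\T)$.

Now we multiply \eqref{virialj} by $\psi\in C_c^\infty(0,\infty)$ with $\psi\geq0$ and pass to the limit. This yields
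\[
\int_0^\infty\psi\,\G(z)+\tfrac14\psi''\|u\|^2\de t\leq E_0\int_0^\infty\psi\de t ,
\]
and \eqref{virial} shows that $\Hr(z)\leq E_0$ a.e.
\end{proof}

A relaxed solution that has lost energy can be restarted so that the loss becomes permanent. Restart arguments of this kind appear in \cite{ELS,DW}. Note that $S_z'(a)=\int_0^a(E_0-\Hr(z))\de t$.

\begin{lemma}[Restart]\label{lem:restart}
Let $z$ be a relaxed solution, and let $a\geq0$ satisfy $S_z'(a)\geq0$ and $\delta:=E_0-\E(z(a))>0$. Then there is a relaxed solution $z^a\in L^\infty(0,\infty;\X)$ with $z^a=z$ on $[0,a)$ and
\[
S_{z^a}(T)\geq\tfrac\delta2(T-a)_+^2\qquad\text{for all }T>0 .
\]
Its norm on $(a,\infty)$ is bounded in terms of $E_0$. If \eqref{C} holds, we can also achieve $\Hr(z^a)\leq E_0-\delta$ a.e.\ in $(a,\infty)$.
\end{lemma}

\begin{proof}
We continue $z$ after time $a$ by the solution from Proposition~\ref{prop:galerkin} with initial data $(v(a),\xi(a))$. The result is a subsolution, and for $T>a$ we have
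\[
S_{z^a}(T)=S_z(a)+(T-a)S_z'(a)+\int_a^T(T-t)\big(E_0-\Hr(z^a)\big)\de t\geq\tfrac\delta2(T-a)^2 .\qedhere
\]
\end{proof}

\section{Existence of weak solutions}\label{sec:weak}

\subsection{Weak solutions with prescribed energy}

We show that the relaxed energy is the only obstruction to replacing a subsolution by a weak solution. The subsolution need not have any regularity beyond Definition~\ref{def:sub}.

\begin{proposition}\label{prop:ci}
Let $z$ be a subsolution, $\tau\geq0$ and $\delta>0$. Let $\bar E\colon(\tau,\infty)\to[0,\infty)$ be lower semicontinuous and bounded on bounded sets, with $\Hr(z(t))<\bar E(t)$ for a.a.\ $t>\tau$. Then there is a subsolution $\tilde z$ with $\tilde z=z$ on $[0,\tau)$ such that
\[
\tilde\sigma=DW(\tilde\xi)\quad\text{a.e.\ in }\Omega\times(\tau,\infty),\qquad\E(\tilde z(t))=\bar E(t)\quad\text{for a.a.\ }t>\tau .
\]
Every closed time interval of length $\delta$ contains a point at which $\tilde u=u$.
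\end{proposition}

\begin{proof}
We call $[a,b]\subset(\tau,\infty)$ \emph{good} if $b-a<\delta$ and there is a subsolution $z^\sharp$ with the following properties:
\begin{itemize}
\item $z^\sharp=z$ and $u^\sharp=u$ outside $(a,b)$;
\item $z^\sharp\in C((a,b);\X)$;
\item $\Hr(z^\sharp(t))<\bar E(t)$ for all $t\in(a,b)$.
\end{itemize}

\textit{Step 1: Almost every $a>\tau$ is the left end point of arbitrarily short good intervals.}
By Lebesgue's differentiation theorem and Egorov's theorem, $(\tau,\infty)$ is, up to a null set, a countable union of compact sets $F$ on each of which
\begin{equation}\label{leb}
\frac1r\int_{t-r}^{t+r}\|z(s)-z(t)\|_\X\de s\leq m(r)\qquad\text{for all }t\in F\text{ and all small }r .
\end{equation}
Here $m$ depends on $F$, is non-decreasing, and $m(r)\to0$ as $r\to0$. Almost every $a\in F$ satisfies $\Hr(z(a))<\bar E(a)$ and is a limit from the right of points $b\in F$. Fix such an $a$, and let $b\in F$ be close to $a$ with $b>a$. Averaging over $(a,b)$, we obtain $\|z(a)-z(b)\|_\X\leq2m(b-a)$ from \eqref{leb}.

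Let $\rho\in C_c^\infty(-1,1)$ be an even probability density, and let $\rho_1(s)=\int_s^1r\rho(r)\de r$, so that $\rho_1(\pm1)=0$. For $\kappa\in(0,1)$ set $\ell(t)=\kappa(t-a)(b-t)/(b-a)$. For $t\in(a,b)$ we define
\begin{align*}
u^\sharp(t)&=\int\rho(s)\,u(t+s\ell(t))\de s,\qquad\qquad \xi^\sharp(t)=\int\rho(s)\,\xi(t+s\ell(t))\de s,\\
v^\sharp(t)&=\int\rho(s)\big(1+s\ell'(t)\big)\,v(t+s\ell(t))\de s,\\
\sigma^\sharp(t)&=\int\Big[\rho(s)\big(1+s\ell'(t)\big)^2+\rho_1(s)\,\ell(t)\ell''(t)\Big]\sigma(t+s\ell(t))\de s .
\end{align*}
Then $z^\sharp\in C((a,b);\X)$, $\partial_tu^\sharp=v^\sharp$ and $\xi^\sharp=\xi_0+\A u^\sharp$. By \eqref{lin}, $v$ is locally Lipschitz continuous with values in $\V^*$, and an integration by parts gives
\[
\int s\rho(s)\,v(t+s\ell)\de s=\ell\int\rho_1(s)\,\partial_tv(t+s\ell)\de s\qquad\text{in }\V^* .
\]
It follows that $\ddt\langle v^\sharp,\varphi\rangle=-\langle\sigma^\sharp,\A\varphi\rangle$ for $\varphi\in\V$. At $a$ and $b$, the pair $(u^\sharp,v^\sharp)$ joins $(u,v)$ continuously in $L^2\times\V^*$. Thus $z^\sharp$, extended by $z$, is a subsolution.

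Let $r$ be the distance from $t$ to the nearer end point of $(a,b)$. Then $\kappa r/2\leq\ell(t)\leq\kappa r$, $|\ell'|\leq\kappa$ and $|\ell\ell''|\leq\kappa^2$. We apply \eqref{leb} at this end point with radius $2r\leq b-a$ and obtain
\[
\|z^\sharp(t)-z(a)\|_\X\leq C\kappa+C\kappa^{-1}m(b-a)\qquad\text{for all }t\in(a,b),
\]
where $C$ is independent of $\kappa$ and $b$. Recall that $\Hr$ is continuous and $\bar E$ is lower semicontinuous. Choosing first $\kappa$ and then $b-a$ small, we see that $[a,b]$ is good.

\textit{Step 2: Functional framework on a good interval.}
We use the Baire category method in the form of \cite{Kirchheim,DLS09}. Let $X_0$ be the set of all $z^\sharp+w$, where $w$ is a perturbation on $(a,b)$ and $\Hr(z^\sharp+w)<\bar E$ everywhere in $(a,b)$. It contains $z^\sharp$, and by \eqref{growth} it is bounded in $L^\infty(a,b;\X)$. Let $X$ be its weak closure in $Y=L^2(a,b;\X)$. Then $X$ is a compact metrizable space. Its elements, extended by $z$, are subsolutions for which $u$ is unchanged outside $(a,b)$.

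Averaging over finer and finer partitions of $\Omega\times(a,b)$ defines operators of finite rank on $Y$ that converge pointwise to the identity. Thus the inclusion of $X$ into $(Y,\|\cdot\|_Y)$ is a pointwise limit of continuous maps. By Baire's theorem it has a point of continuity $\tilde z\in X$. Choose $z_j\in X_0$ with $z_j\rightharpoonup\tilde z$. Then $z_j\to\tilde z$ strongly in $Y$. Moreover, the following situation is impossible:
\begin{equation}\label{star}
\begin{minipage}{0.85\textwidth}
there is $\mu_0>0$ such that for every large $j$ there are perturbations $w^\omega\rightharpoonup0$ with $z_j+w^\omega\in X_0$ and $\|w^\omega\|_{L^1(\Omega\times(a,b))}\geq\mu_0$ for all large $\omega$.
\end{minipage}
\end{equation}
Indeed, \eqref{star} would produce a diagonal sequence in $X_0$ that converges to $\tilde z$ weakly but not strongly.

\textit{Step 3: The constitutive relation.}
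Suppose that $\tilde z\notin K$ on a set of positive measure. Then there are a compact set $M_0\subset Z\setminus K$, a compact interval $I\subset(a,b)$ and $\mu>0$ such that $\tilde z\in M_0$ on a subset of $\Omega\times I$ of measure at least $3\mu$. Let $M\subset Z\setminus K$ be a compact neighborhood of $M_0$, and let $\gamma$ be the constant from Lemma~\ref{lem:segment}.

Fix $j$ and $\eps>0$. Since $z_j\in C(I;\X)$, there is a step function $y$ with $\|y(t)-z_j(t)\|_\X\leq\eps$ for all but finitely many $t\in I$. We take $y$ constant on each of finitely many disjoint open boxes $Q_i\times I_i\subset\Omega\times I$ and equal to $0\in K$ elsewhere. If $j$ is large and $\eps$ is small, $y$ is close to $\tilde z$ in $L^1(\Omega\times I)$. The boxes on which the value $y_i$ of $y$ lies in $M$ then have total measure at least $2\mu$.

For each of these boxes, Lemma~\ref{lem:segment} provides $(\hat\xi_i,\hat\sigma_i)$, and Lemma~\ref{lem:wave} provides $\hat v_i$, $n_i$ and $c_i$. Let $\hat z_i=(\hat v_i,\hat\xi_i,\hat\sigma_i)$. Since $|\hat v_i|^2=\hat\xi_i\cdot\hat\sigma_i$, the quadratic part of $h$ is affine in the direction $\hat z_i$. Hence there is $\beta_i\in\R$ with
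\[
h(y_i+s\hat z_i)=h(y_i)+s\beta_i\qquad\text{for }|s|\leq1 .
\]
Choose $\chi_i\in C_c^\infty(Q_i\times I_i)$ with $0\leq\chi_i\leq1$ and $\chi_i=1$ on half of the box. Let $w^\omega$ be the sum of the corresponding plane waves. For large $\omega$, it is bounded by a constant depending only on $\gamma$. On the $i$-th box we have, uniformly as $\omega\to\infty$,
\[
h(y+w^\omega)=h(y)+\beta_i\chi_i\cos\big(\omega(n_i\cdot x-c_it)\big)+o(1).
\]
Because $n_i\neq0$, the spatial integral of the oscillating term tends to zero uniformly in $t$. The Lipschitz continuity of $\Hr$ now gives
\[
\Hr(z_j(t)+w^\omega(t))\leq\Hr(z_j(t))+L\eps+o(1)\qquad\text{uniformly for }t\in I,
\]
with $L$ independent of $\eps$. The function $\bar E-\Hr(z_j)$ is lower semicontinuous and positive, so it has a positive minimum on $I$. For small $\eps$ and large $\omega$ we conclude that $z_j+w^\omega\in X_0$. On the other hand, $w^\omega\rightharpoonup0$ and $\liminf_{\omega\to\infty}\|w^\omega\|_{L^1}\geq\frac2\pi\gamma\mu$. This is \eqref{star}. Hence $\tilde z\in K$ a.e.\ in $\Omega\times(a,b)$.

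\textit{Step 4: The energy.}
The strong convergence implies $\Hr(z_j)\to\Hr(\tilde z)=\E(\tilde z)$ in $L^1(a,b)$. Thus $\E(\tilde z)\leq\bar E$ a.e. Suppose that the inequality is strict on a set of positive measure. Then there is $\mu>0$ such that, for all large $j$, the open set $O_j=\{t\in(a,b)\mid\bar E(t)-\Hr(z_j(t))>\mu\}$ has measure greater than $\mu$.

Fix a cube $Q\subset\Omega$ and a cut-off $\chi\in C_c^\infty(Q\times O_j)$ with $0\leq\chi\leq1$ that equals $1$ on half of $Q\times O_j$. We use Lemma~\ref{lem:wave} with $\hat\sigma=0$ and a small $\hat\xi\neq0$ that is independent of $j$. By the Lipschitz continuity of $\Hr$, we can choose $\hat\xi$ so small that adding $w^\omega$ changes $\Hr(z_j)$ by less than $\mu$ for large $\omega$. This is again \eqref{star}. Hence $\E(\tilde z)=\bar E$ a.e.\ in $(a,b)$.

\textit{Step 5: Gluing.}
By Step~1 and Vitali's covering theorem, there are countably many disjoint good intervals that cover $(\tau,\infty)$ up to a null set. On each of them we replace $z$ by the function obtained in Steps~2--4. Finitely many replacements give a subsolution. By \eqref{growth} and the local bound on $\bar E$, these subsolutions are bounded in $L^\infty_{\rm loc}(\X)$. They converge for a.a.\ $t$, so their limit $\tilde z$ is a subsolution. Finally, $\tilde u=u$ outside the interiors of the intervals, whose lengths are less than $\delta$.
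\end{proof}

Strict relaxed solutions leave room for an admissible energy profile.

\begin{lemma}\label{lem:profile}
Let $z$ be a relaxed solution that is strict after $\tau$, and let $B\in C([0,\infty))$ satisfy $\Hr(z)<B$ a.e. Then there is a lower semicontinuous function $\bar E$ on $(\tau,\infty)$ with $0\leq\bar E\leq B$ and $\Hr(z)<\bar E$ a.e.\ such that
\begin{equation}\label{profile}
\int_\tau^T(T-t)\big(\bar E-\Hr(z)\big)\de t\leq S_z(T)\qquad\text{for all }T>\tau .
\end{equation}
In addition, $\int_\tau^\infty(\bar E-\Hr(z))\de t$ can be made arbitrarily small.
\end{lemma}

\begin{proof}
Let $(t_i)_{i\in\mathbb Z}$ increase from $\tau$ to $\infty$, and choose
\[
0<\eps_i\leq2^{-|i|-2}\inf_{T\geq t_i}S_z(T)/T .
\]
By the Vitali--Carath\'eodory theorem there is a non-negative lower semicontinuous function $E_i>\Hr(z)$ on $(t_i,t_{i+1})$ with $\int_{t_i}^{t_{i+1}}(E_i-\Hr(z))\de t\leq\eps_i$. Set $\bar E=\min\{E_i,B\}$ on $(t_i,t_{i+1})$ and $\bar E(t_i)=0$. The left-hand side of \eqref{profile} is at most $T\sum_{t_i<T}\eps_i\leq S_z(T)$. For the last assertion we decrease the numbers $\eps_i$.
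\end{proof}

Suppose that $z$ as in Lemma~\ref{lem:profile} takes values in $K$ on $(0,\tau)$. Then Proposition~\ref{prop:ci}, applied with this profile $\bar E$, yields a weak solution $\tilde z$. It is admissible, since for $T>\tau$
\begin{equation}\label{Stilde}
S_{\tilde z}(T)=S_z(T)-\int_\tau^T(T-t)\big(\bar E-\Hr(z)\big)\de t\geq0 .
\end{equation}

\subsection{Proof of the main results}\label{subsec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
The first assertion follows from Propositions~\ref{prop:virial} and~\ref{prop:galerkin}. Let $t_*$ be the supremum of all $T\geq0$ such that every relaxed solution satisfies
\begin{equation}\label{rigid}
\E(z)=\Hr(z)=E_0\qquad\text{a.e.\ in }(0,T).
\end{equation}

\textit{Step 1: Before $t_*$.}
By Lemma~\ref{lem:h}, every relaxed solution takes values in $K$ on $(0,t_*)$. If $z_1$ and $z_2$ are relaxed solutions, so is their mean, and all three have energy $E_0$ a.e.\ in $(0,t_*)$. Since $\E$ is convex, and strictly convex in $v$, we obtain $v_1=v_2$ there. Then also $\xi_1=\xi_2$ and $\sigma_1=\sigma_2$. This proves (i).

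\textit{Step 2: A strict relaxed solution.}
Let $t_*<T<\infty$, and let $z$ be a relaxed solution that violates \eqref{rigid}. We claim that there is $a\in(0,T)$ with $S_z'(a)\geq0$ and $\E(z(a))<E_0$.

If $S_z=0$ on $[0,T]$, then $\Hr(z)=E_0$ a.e., so $\E(z)<E_0$ on a set of positive measure, and the claim follows. Otherwise $S_z'$ is positive somewhere in $(0,T)$, because $S_z\geq0$ and $S_z(0)=0$. The function $S_z'$ is Lipschitz continuous with $S_z'(0)=0$. Hence $S_z'>0$ and $S_z''>0$ hold simultaneously on a set of positive measure. Almost everywhere on this set we have $\E(z)\leq\Hr(z)=E_0-S_z''<E_0$, which proves the claim.

We apply the claim with $T=t_*+1/j$. Lemma~\ref{lem:restart} gives relaxed solutions $z_j\in L^\infty(0,\infty;\X)$ with $S_{z_j}(T)\geq\frac{\delta_j}2(T-a_j)_+^2$, where $\delta_j>0$ and $a_j<t_*+1/j$. Choose $\theta_j>0$ with $\sum_j\theta_j=1$ such that $z^\circ=\sum_j\theta_jz_j$ converges absolutely in $L^\infty(0,\infty;\X)$. By Proposition~\ref{prop:virial},
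\[
S_{z^\circ}(T)\geq\sum_j\frac{\theta_j\delta_j}{2}(T-a_j)_+^2 .
\]
Thus $z^\circ$ is a bounded relaxed solution that is strict after $t_*$.

\textit{Step 3: After $t_*$.}
Let $t_*<\infty$. We apply Lemma~\ref{lem:profile} and Proposition~\ref{prop:ci} to $z^\circ$ with $\tau=t_*$ and a constant $B$. By Step~1 and \eqref{Stilde} we obtain an admissible weak solution in $L^\infty(0,\infty;\X)$ with energy $\bar E$ a.e.\ in $(t_*,\infty)$. For $T>t_*$, the number $\int_{t_*}^T(\bar E-\Hr(z^\circ))\de t$ is positive and can be made arbitrarily small. It therefore takes infinitely many values, which proves (ii).

\textit{Step 4: Weak closure.}
If admissible weak solutions $(v_j,\xi_j)$ converge weakly$^*$, then $DW(\xi_j)$ converges weakly$^*$ along a subsequence. The limit is a relaxed solution by Proposition~\ref{prop:virial}.

Conversely, let $z$ be a relaxed solution. If $t_*=\infty$, it is an admissible weak solution by Step~1. Otherwise, $z_\theta=(1-\theta)z+\theta z^\circ$ is strict after $t_*$ for each $\theta\in(0,1)$, since $S_{z_\theta}\geq\theta S_{z^\circ}$. There is a continuous function $B$ with $\Hr(z_\theta)<B$ a.e.\ for all $\theta$. Lemma~\ref{lem:profile} and Proposition~\ref{prop:ci} with $\delta=\theta$ give admissible weak solutions $\tilde z_\theta$ that are bounded in $L^\infty_{\rm loc}(\X)$. The functions $\tilde u_\theta-u_\theta$ are locally Lipschitz continuous in $L^2$, uniformly in $\theta$, and they vanish somewhere in every interval of length $\theta$. Hence $\tilde u_\theta\to u$ in $L^2$, locally uniformly in time, as $\theta\to0$. Together with the bounds, this shows that $(\tilde v_\theta,\tilde\xi_\theta)$ converges weakly$^*$ to $(v,\xi)$.
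\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $t_*=\infty$, the relaxed solution from Proposition~\ref{prop:galerkin} is a bounded admissible weak solution. If $t_*<\infty$, such a solution was constructed in Step~3 above.

Now assume \eqref{C}. Let $z$ be the relaxed solution from Proposition~\ref{prop:galerkin} with $\Hr(z)\leq E_0$ a.e. Then $S_z'\geq0$, and $\E(z(t))\leq E_0$ for all $t$ by weak lower semicontinuity. Set
\[
\tau=\inf\{t\geq0\mid\E(z(t))<E_0\}.
\]
On $(0,\tau)$ we have $\E(z)=\Hr(z)=E_0$ a.e., so $z$ takes values in $K$ there. If $\tau=\infty$, we are done.

Otherwise choose $a_j\in[\tau,\tau+\eps/2]$ with $a_j\to\tau$ and $\delta_j=E_0-\E(z(a_j))>0$. Let $z_j=z^{a_j}$ be as in Lemma~\ref{lem:restart}. These functions are uniformly bounded and equal $z$ on $[0,\tau)$. For $\theta\in(0,1)$ set
\[
z^\circ=(1-\theta)z_1+\theta\sum_{j\geq1}2^{-j}z_j .
\]
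This relaxed solution is strict after $\tau$. We have $\Hr(z^\circ)\leq\Hr(z_1)+L\theta$ a.e.\ for some $L>0$ independent of $\theta$, and we fix $\theta$ with $2L\theta\leq\min\{\eps,\delta_1/2\}$. Let $\bar E$ be the profile from Lemma~\ref{lem:profile} for $z^\circ$, and define for $t>\tau$
\[
\bar E_1(t)=\begin{cases}
\min\{\bar E(t),E_0+2L\theta\}&\text{if }t<a_1,\\
\min\{\bar E(t),E_0-\delta_1/2\}&\text{if }a_1\leq t\leq\tau+\eps,\\
E_0&\text{if }t>\tau+\eps .
\end{cases}
\]
This function is lower semicontinuous, and $\Hr(z^\circ)<\bar E_1$ a.e. Proposition~\ref{prop:ci} yields a bounded weak solution $\tilde z$ with energy $E_0$ a.e.\ in $(0,\tau)$ and $\bar E_1$ a.e.\ in $(\tau,\infty)$.

Since $\bar E_1\leq\bar E$ on $(\tau,\tau+\eps]$, we have $S_{\tilde z}\geq0$ on $[0,\tau+\eps]$ as in \eqref{Stilde}. On $[\tau+\eps,\infty)$ the function $S_{\tilde z}$ is affine, with slope
\[
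\int_\tau^{\tau+\eps}(E_0-\bar E_1)\de t\geq\frac\eps2\Big(\frac{\delta_1}2-2L\theta\Big)\geq0 .
\]
Hence $\tilde z$ is admissible. The bound $\E(\tilde z(t))\leq E_0+\eps$ extends to all $t$ by weak lower semicontinuity.
\end{proof}

\section{Two model problems}\label{sec:models}

\subsection{Quasilinear wave equations}

Let $\Omega\subset\R^d$ be bounded and open, and consider
\begin{equation}\label{waveIBVP}
\begin{aligned}
\partial_t^2y-\di DW(\nabla y)&=0&&\text{in }\Omega\times(0,\infty),\\
y&=0&&\text{on }\partial\Omega\times(0,\infty),\\
(y,\partial_ty)(\cdot,0)&=(y_0,v_0)&&\text{in }\Omega .
\end{aligned}
\end{equation}
We choose $\A=\nabla$, $\V=W_0^{1,p}(\Omega)$ and $\xi_0=\nabla y_0$, and we set $y=y_0+u$. Theorem~\ref{thm:main} then takes the following form.

\begin{theorem}\label{thm:wave}
Let $W$ satisfy Hypothesis~\ref{hypo}(a) with $p>2$. For all $y_0\in W_0^{1,p}(\Omega)$, $v_0\in L^2(\Omega)$ and $\eps>0$, problem \eqref{waveIBVP} has a weak solution
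\[
y\in L^\infty(0,\infty;W_0^{1,p}(\Omega)),\qquad\partial_ty\in L^\infty(0,\infty;L^2(\Omega)).
\]
Its energy satisfies \eqref{adm}, never exceeds $E_0+\eps$, and equals $E_0$ at almost all times outside an interval of length $\eps$.
\end{theorem}

This includes $W(\xi)=\frac1p|\xi|^p$ and $W(\xi)=\frac1p\sum_j|\xi_j|^p$. It also includes $W(\xi)=\frac12|\xi|^2+\frac14|\xi|^4$, for which Proposition~\ref{prop:ws} shows that the solution agrees with the classical one as long as the latter exists. Convexity of $W$ can be dropped if \eqref{adm} is not required.

\begin{corollary}
Let $p>2$, and let $W$ satisfy Hypothesis~\ref{hypo}(a) except for convexity. For all $y_0\in W_0^{1,p}(\Omega)$, $v_0\in L^2(\Omega)$ and every constant
\[
\bar E>\int_\Omega\tfrac12|v_0|^2+W^{**}(\nabla y_0)\de x ,
\]
problem \eqref{waveIBVP} has a global weak solution whose energy equals $\bar E$ for a.a.\ $t$.
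\end{corollary}

\begin{proof}
By superlinear growth, every $\zeta\in\R^d$ is a convex combination of points of the closed set $\Gamma=\{W=W^{**}\}$ on whose convex hull $W^{**}$ is affine. Every subgradient of $W^{**}$ at $\zeta$ equals the value of $DW$ at each of these points. Hence $W^{**}$ satisfies Hypothesis~\ref{hypo}(a), and $DW^{**}=DW$ on $\Gamma$.

Define $g$ and $h$ with $W^{**}$ in place of $W$. By the decomposition above, the minimizer in \eqref{g} can be chosen with all points in $\Gamma$. The proof of Lemma~\ref{lem:segment} therefore works with $K$ replaced by $K_0=\{z\in K\mid\xi\in\Gamma\}$, and so does Step~3 in the proof of Proposition~\ref{prop:ci}. We apply that proposition with $\tau=0$ to the relaxed solution from Proposition~\ref{prop:galerkin} that satisfies the pointwise bound. The result takes values in $K_0$, where $W$ and $W^{**}$ agree together with their derivatives.
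\end{proof}

\subsection{Maxwell's equations in a Kerr medium}

Let $\Omega=\mathbb T^3$, or let $\Omega\subset\R^3$ be a bounded open set. We consider
\begin{equation}\label{kerr}
\partial_t\mathbf H+\curl\mathbf E=0,\qquad\partial_t\mathbf D-\curl\mathbf H=0,\qquad\mathbf D=\mathbf E+|\mathbf E|^2\mathbf E .
\end{equation}
Let $W$ be the convex conjugate of $\frac12|\mathbf E|^2+\frac14|\mathbf E|^4$. Then $\mathbf E=DW(\mathbf D)$ and $W(\mathbf D)=\frac12|\mathbf E|^2+\frac34|\mathbf E|^4$. The function $W$ is smooth with positive definite Hessian, and it satisfies Hypothesis~\ref{hypo}(a) with $p=4/3$. Thus \eqref{kerr} is of the form \eqref{eq} with $\A=\curl$ and $(v,\xi,\sigma)=(\mathbf H,\mathbf D,\mathbf E)$.

We take for $\V$ the whole graph space. On a bounded domain this is the weak form of the boundary condition $\mathbf E\times\nu=0$ for a perfect conductor, where $\nu$ is the outer normal. On the torus, \eqref{C} holds because $4/3>6/5$. Theorem~\ref{thm:main} gives the following result.

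\begin{theorem}\label{thm:kerr}
For all $\mathbf H_0\in L^2(\Omega;\R^3)$ and $\mathbf E_0\in L^4(\Omega;\R^3)$, system \eqref{kerr} has a weak solution
\[
\mathbf H\in L^\infty(0,\infty;L^2(\Omega;\R^3)),\qquad\mathbf E\in L^\infty(0,\infty;L^4(\Omega;\R^3)),
\]
with initial data $(\mathbf H,\mathbf D)(0)=(\mathbf H_0,\mathbf E_0+|\mathbf E_0|^2\mathbf E_0)$, whose energy satisfies \eqref{adm}. The distributions $\di\mathbf H$ and $\di\mathbf D$ are constant in time. The solution coincides with any strong solution in the sense of Proposition~\ref{prop:ws} that has the same data. If $\Omega=\mathbb T^3$ and $\eps>0$, it can be chosen such that its energy never exceeds $E_0+\eps$ and equals $E_0$ at almost all times outside an interval of length $\eps$.
\end{theorem}

\end{document}
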